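\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\title{Gaussian fluctuations along last passage geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In exponential last passage percolation, averages of local observables along a geodesic are known to converge. We determine their fluctuations. Every local observable satisfies a functional central limit theorem on the scale $n^{1/2}$, and the limiting Brownian motion is independent of the Tracy--Widom limit of the passage time and of the scaling limit of the path. The variance is positive for the number of corners and for every nonaffine function of a single weight. The proof rests on a bridge representation for the two passage time profiles that meet at the geodesic.
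\end{abstract}

\section{Introduction}

A last passage geodesic is selected by a global optimization. The weights on it are therefore neither typical nor independent, and their sum has non-Gaussian fluctuations of order $n^{1/3}$. This paper shows that the sum of the weights is exceptional: the sum of their squares, for instance, obeys a classical central limit theorem.

\subsection*{The question}
Let $\om(v)$, $v\in\Z^2$, be independent exponential variables of rate $1$. The \textbf{passage time} $G(u,v)$ is the largest total weight of an up-right path from $u$ to $v$, endpoints included, and the maximizing path is the \textbf{geodesic}. Fix $\ka>0$ and integers $x_n=\ka n+O(1)$. Let $\Ga_n$ be the geodesic from $(0,0)$ to $(x_n,n-1)$.

A \textbf{local observable} assigns to each vertex $v$ of a path $\Ga$ a number $f(v)$, given by a fixed measurable function of
\[
\big(\om(v+u),\ \mathbf 1\{v+u\in\Ga\}\big)_{\|u\|_\infty\le R}
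\]
that is bounded by a polynomial in these weights. Examples are $g(\om(v))$ and the indicator that $v$ is a corner of $\Ga$.

Martin, Sly and Zhang \cite{MSZ} proved that the empirical law of the environment along $\Ga_n$ converges. This is a law of large numbers for $\sum_{v\in\Ga_n}f(v)$. Such sums have long been expected to fluctuate on the scale $n^{1/2}$. Fisher and Huse \cite{FH} predicted this for the energy and the entropy of a directed polymer, whose fluctuations should cancel to leading order in the free energy. The same expectation for sums of local terms along a geodesic appears in \cite[Section 3.1]{BM}. We confirm it for exponential last passage percolation, and identify the limit.

\subsection*{The central limit theorem}

\begin{theorem}\label{T:clt}
For every $\ka>0$ and every local observable $f$ there are $\mu\in\R$ and $\sigma\ge0$ such that
\[
\frac1{\sqrt n}\Big(\sum_{v\in\Ga_n}f(v)-\mu n\Big)\Rightarrow N(0,\sigma^2).
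\]
If $f(v)=g(\om(v))$, then $\sigma=0$ if and only if $g$ agrees almost everywhere with an affine function. If $f$ counts corners, then $\sigma>0$.
\end{theorem}

By the Cram\'er--Wold device, any finite family of observables is jointly Gaussian in the limit. This applies, for example, to finitely many values of the empirical distribution function of the weights on $\Ga_n$.

Partial sums also feel the transversal fluctuations of the path, and these must be subtracted. Let $z_j$ be the column in which the path enters row $j$, with $z_n=x_n$ for $\Ga_n$. Let $\phi_j$ be the sum of $f$ over the vertices of the path in row $j$. For constants $a,b$ set
\begin{equation}\label{E:chi}
\chi_j=\phi_j-a-b(z_{j+1}-z_j),\qquad X_n(k/n)=\frac1{\sqrt n}\sum_{j=0}^{k-1}\chi_j,
\end{equation}
and extend $X_n$ to $[0,1]$ by linear interpolation. Also put
\[
L_n=\frac{G(0,(x_n,n-1))-(1+\sqrt\ka)^2n}{n^{1/3}},\qquad \Pi_n(s)=\frac{z_{\lfloor sn\rfloor}-\ka sn}{n^{2/3}}.
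\]
By \cite{DV2}, $(L_n,\Pi_n)$ converges in law, jointly with the rescaled passage times, to a pair $(L,\Pi)$. Up to scale factors, $\Pi$ is a geodesic in the directed landscape and $L$ is its length, a GUE Tracy--Widom variable.

\begin{theorem}\label{T:fclt}
There are $a,b\in\R$, depending only on $f$ and $\ka$, such that
\[
(X_n,L_n,\Pi_n)\Rightarrow(\sigma B,L,\Pi),
\]
where $B$ is a standard Brownian motion independent of $(L,\Pi)$, and paths carry the uniform topology. The convergence $X_n\Rightarrow\sigma B$ also holds for the semi-infinite geodesic from the origin in direction $(\ka,1)$.
\end{theorem}

\subsection*{A bridge representation around the geodesic}
Dauvergne and Vir\'ag \cite{DV} study the Airy line ensemble by conditioning on its values on a grid. Between grid points the lines are bridges, and they interact only where they are jammed together. A determinant estimate shows that jamming is rare.

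Our argument has a similar structure, across a row. The passage time profiles from the past and from the future form two ordered lines, which touch where the geodesic crosses the row. We condition on the lines outside a window of width $w$ around that point, and resample the bridges inside. The proof balances two estimates.
\begin{itemize}
\item For the right $a$ and $b$, the conditional mean of $\chi_0$ is of order $w^{-1}$.
\item The resampling can be felt $j$ rows away only if a third line is jammed against the first two. This has probability of order $(w/j^{2/3})^2$.
\end{itemize}
In $L^2$, each dyadic $w$ then contributes $w^{-1}\cdot w/j^{2/3}$. To state the result, let $\bP$ be the stationary law of the environment around a geodesic, constructed in Section~\ref{S:stat}. Let $\cM_{-j,j}$ be the $\sigma$-algebra defined there, which records the weights and the path below row $-j$ and from row $j$ upward, as well as the passage time in between.

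\begin{theorem}\label{T:decor}
For every $\ep>0$ there is $C$ such that for all $j\ge1$,
\[
\big\|\bE[\chi_0\mid\cM_{-j,j}]\big\|_2\le Cj^{-2/3+\ep}.
\]
\end{theorem}

Summed over $n$ rows this bound is $n^{1/3+\ep}$, the scale of the passage time. Since this is much smaller than $n^{1/2}$, martingale methods apply.

\subsection{Related work}
The closest earlier result is the law of large numbers of \cite{MSZ}. Bates \cite{Bates} proved laws of large numbers for empirical measures along geodesics in first passage percolation, for generic weight laws. Dauvergne, Sarkar and Vir\'ag \cite{DSV} described the environment around a geodesic in the directed landscape. A central limit theorem for additive functionals of geodesics in a mean-field model was recently given by Dey and Kim \cite{DK}. We know of no earlier result of this kind in planar last passage percolation. Our proof is specific to exponential weights, and it gives no closed formula for $\sigma$.

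The terms bridge representation and jamming come from \cite{DV}, which also uses difference quotients inside a determinant to bound jamming probabilities. As in \cite{MSZ}, we view the geodesic as a competition interface \cite{FP}. The law $\bP$ is a row-by-row counterpart of the law of TASEP seen from an isolated second class particle \cite{FFK}. The comparison with two independent walks in Section~\ref{S:jam} is due to Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS1}. Removing a linear term and summing over dyadic windows is familiar from the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}.

\subsection*{Organization of the paper}
Section~\ref{S:prelim} collects known facts and two localization lemmas. Section~\ref{S:stat} constructs $\bP$. The two estimates above are proved in Sections~\ref{S:bridge} and~\ref{S:jam}. Section~\ref{S:sclt} proves Theorem~\ref{T:decor} and a conditional central limit theorem under $\bP$. Section~\ref{S:transfer} deduces Theorem~\ref{T:fclt}. Section~\ref{S:var} treats the variance and completes Theorem~\ref{T:clt}.

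\section{Preliminaries}\label{S:prelim}

Define $\rho\in(0,1)$ by $\ka=\ka(\rho)=\rho^2/(1-\rho)^2$. A \textbf{$\rho$-walk} is a function on $\Z$ with independent exponential increments of rate $\rho$. Constants $c,C>0$ may change from line to line. They may depend on $\rho$, on $f$, and on other parameters that have been fixed.

\subsection*{Busemann functions}
Up to additive constants, define
\[
H(v)-H(u)=\lim_{p}\,[G(u,p)-G(v,p)],\qquad F(v)-F(u)=\lim_p\,[G(-p,v)-G(-p,u)],
\]
where $p\to\infty$ in direction $(\ka,1)$. Then
\begin{equation}\label{E:omega}
\om(v)=\min\big(H(v+e_1),H(v+e_2)\big)-H(v),
\end{equation}
and the semi-infinite geodesic from any vertex always steps to the neighbour with the smaller value of $H$. Write $H_k=H(\cdot,k)$ and $F_k=F(\cdot,k-1)$. Their increments depend on the rows $\ge k$ and $<k$ respectively. For $k<j$,
\begin{equation}\label{E:rec}
\begin{split}
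H_k(x)&=\min_{y\ge x}\,[H_j(y)-G((x,k),(y,j-1))],\\
F_j(y)&=\max_{x\le y}\,[F_k(x)+G((x,k),(y,j-1))].
\end{split}
\end{equation}
The \textbf{rotation} $(x,j)\mapsto(-x,-1-j)$ exchanges $F$ and $-H$. We use the following standard facts and their rotated versions.

\textbf{(P1)} \cite{BCS,Se} Each $H_k$ is a $\rho$-walk. The \textbf{dual weights} $\xi(v)=H(v)-\max(H(v-e_1),H(v-e_2))$ in the rows $\ge1$ are independent rate $1$ exponentials, independent of $h=H_0$. With $G^\xi$ denoting passage times for $\xi$,
\begin{equation}\label{E:forward}
H(y,j)=\max_{x\le y}\,[h(x)+G^\xi((x,1),(y,j))],\qquad j\ge1.
\end{equation}

\textbf{(P2)} \cite{FS,BBS1} Let $\rho_-<\rho_+$, with Busemann functions $H^-,H^+$. The increments of $H^-_k$ to the right of a given point are independent of those of $H_k^+$ to its left. Suppose that from every point of an interval in row $k$, the $\rho_-$-geodesic passes to the left of a vertex $p$ and the $\rho_+$-geodesic passes to its right. Then on that interval the increments of $-G(\cdot,p)$ are at least those of $H^+_k$ and at most those of $H_k^-$.

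\textbf{(P3)} \cite{BSS,BBB} For $1\le r\le n^{1/3}$, with probability at least $1-Ce^{-cr}$, all vertices $(x,j)$ with $j\le n$ on the semi-infinite geodesic from $0$ satisfy $|x-\ka j|\le rn^{2/3}$. The constants are locally uniform in $\rho$.

\textbf{(P4)} \cite{BSS,SS,BBS2} The semi-infinite geodesics from $(\pm w,0)$ merge below row $n$ with probability at least $1-C(w/n^{2/3})^c$. For fixed $\ep>0$, the geodesics from $0$ to the points $(y,n-1)$ with $|y-x_n|\le\delta n^{2/3}$ all agree below row $(1-\ep)n$, with probability tending to $1$ as $n\to\infty$ and then $\delta\to0$.

\textbf{(P5)} \cite{Jo,BCS} The sequence $n^{-1/3}[H(x_n,n)-H(0)-G(0,(x_n,n-1))]$ is tight.

\subsection*{Evolution from a general profile}
Given an increasing function $h$ and independent rate $1$ exponentials $\xi$, we can take \eqref{E:forward} as the definition of $H$, and \eqref{E:omega} as the definition of $\om$ in the rows $\ge0$. We define a path from $(z_0,0)$ by always stepping to the neighbour with smaller $H$.

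The maximizer $x$ in \eqref{E:forward} is the \textbf{root} of $(y,j)$. It is nondecreasing in $y$. The maximizing path, started from $(x,0)$, is the \textbf{dual geodesic} of $(y,j)$. Our path turns up at $(x,j)$ exactly when the dual geodesic of $(x+1,j+1)$ arrives from below. Induction on $j$ therefore gives
\begin{equation}\label{E:interface}
z_j=\max\{y:\text{the root of }(y,j)\text{ is at most }z_0\}.
\end{equation}

The first lemma controls boundedly many rows. Let $\theta=(1/\rho-1)/4$. Call a profile $h$ \textbf{$K$-tame} if
\[
|h(y)-h(x)-(y-x)/\rho|\le\theta(y-x)+K\log(2+|x|+|y|)\qquad\text{for all }x\le y.
\]
Call a row of weights $K$-tame if its partial sums satisfy this with slope $1$ in place of $1/\rho$. By Chernoff's bound, a $\rho$-walk and a row of independent weights are $K$-tame with probability at least $1-Ce^{-cK}$.

\begin{lemma}\label{L:tame}
Let $K\ge2$, and let $h$ and $\xi(\cdot,1)$ be $K$-tame. Then both $H(y,1)-h(y)$ and the distance from $y$ to the root of $(y,1)$ are at most $K^C\log(2+|y|)$. Moreover, $H_1$ and $\om(\cdot,0)$ are $K^C$-tame.
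\end{lemma}

\begin{proof}
The root $x$ satisfies $h(y)-h(x)\le\sum_{x\le i<y}\xi(i,1)$. Hence $\theta(y-x)\le K\log(2+|x|+|y|)$, which gives all claims but the last. For that, put $J(x)=H(x,1)-h(x)$ and sum the identity $\om(x,0)-\xi(x+1,1)=J(x)-J(x+1)$.
\end{proof}

The second lemma works on the scale $n^{2/3}$. Set
\[
Q_n(h)=1+\sup_x\frac{|h(x)-h(0)-x/\rho|}{n^{1/3}+|x|n^{-1/3}}.
\]
For a $\rho$-walk, $Q_n$ has exponential tails uniformly in $n$.

\begin{lemma}\label{L:local}
Let $h$ be deterministic, let $CQ_n(h)\le K\le n^{1/4}$, and put $W=\lfloor Kn^{2/3}\rfloor$. With probability at least $1-Ce^{-cK}$, every vertex $(y,j)$ of the tube
\[
\{(y,j):1\le j\le n,\ |y-\ka j|\le W/2\}
\]
has its root within $W/10$ of $y-\ka j$.
\end{lemma}

On this event, \eqref{E:interface} shows that $|z_j-\ka j|\le W/4$ for all $j\le n$, provided $|z_0|\le W/10$.

\begin{proof}
Let $\ell=W/100$, and fix $y$ such that $x_0=y-\ka n$ lies in $[-W,W]$. Let $h'$ be an independent $\rho'$-walk, where $\rho'=\rho-c_1Kn^{-1/3}$ and $c_1$ is small. By the rotation of (P3), the root $x'$ of $(y,n)$ for $h'$ is within $\ell/2$ of $x_0$ with probability $1-Ce^{-cK}$.

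Suppose the root $x$ for $h$ exceeds $x_0+\ell$. Optimality of both roots gives $h(x)-h(x')\ge h'(x)-h'(x')$. The left side is at most $(x-x')(1/\rho+CQ_nn^{-1/3})$. With probability $1-Ce^{-cK}$ the right side is at least $(x-x')(1/\rho+cKn^{-1/3})$, simultaneously for all such $x,x'$. This is a contradiction. Taking $\rho'>\rho$ excludes $x<x_0-\ell$ in the same way.

The dual geodesic of $(y,n)$ therefore lies between those of $(y\pm3\ell,n)$ for a $\rho$-walk. By (P3) it stays within $4\ell$ of the line $j\mapsto x_0+\ka j$. Apply this to a grid of points $y$ with spacing $\ell$, and use the monotonicity of roots.
\end{proof}

\section{The stationary geodesic}\label{S:stat}

A bi-infinite geodesic should enter row $0$ at the minimum of $H_0-F_0$. In this section we condition the origin to be that minimum.

Let $\eta_i$, $i\in\Z\setminus\{0\}$, be independent vectors in $\mathbb C^2$ with density proportional to $e^{-\rho|\eta|^2}$. Put $M^\pm_x=\sum_{i=1}^x\eta_{\pm i}\eta_{\pm i}^*$. With $\la_1\ge\la_2$ denoting eigenvalues, define for $x\ge0$
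\begin{equation}\label{E:wishart}
\begin{aligned}
H_0(x)&=\la_1(M_x^+),&F_0(x)&=\la_2(M^+_{x+1}),\\
H_0(-x)&=-\la_2(M^-_{x+1}),&F_0(-x)&=-\la_1(M_x^-).
\end{aligned}
\end{equation}
Using independent dual weights, evolve $H_0$ upward as in Section~\ref{S:prelim}, and evolve $F_0$ downward by the rotated rule. This defines $\om$ on $\Z^2$, and a bi-infinite path through $(0,-1)$ and $(0,0)$. Extend $F$ and $H$ to all rows by \eqref{E:rec}. Let $\bP$ be the law of this configuration. It is invariant under the rotation.

By Weyl's inequality, increments of $F_0$ and $H_0$ on either side of $0$ lie between the two eigenvalues of an increment of $M^\pm$. Since $\bE\eta\eta^*=I/\rho$, the tail bounds for tameness and for $Q_n$ hold for these profiles as they do for $\rho$-walks. In particular, the construction is well defined by Lemma~\ref{L:tame}.

The eigenvalues of $M_x^+$ form a Markov chain \cite{DW}. Its kernel is that of two independent $\rho$-walks, killed unless $\la_2(x+1)\le\la_1(x)$, and Doob transformed by $\la_1-\la_2$. At $x=1$ we have $\la_2=0$, and $\la_1$ is a size-biased exponential. Integrating out the last increment of $\la_1$, we see that $(F_0,H_0)$ on $[0,N]$ has density
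\[
\mathbf 1\{H_0>F_0\text{ on }[1,N]\}\,\big(1+\rho(H_0-F_0)(N)\big)
\]
with respect to two independent $\rho$-walks. The same holds on the left.

We will use this in the following form. For independent $\rho$-walks $F_0,H_0$, let $\zeta$ minimize $H_0-F_0$ on $[-N,N]$, and let $V_\pm=1+\rho[(H_0-F_0)(\pm N)-(H_0-F_0)(\zeta)]$. If $\Phi\ge0$ is a function of the increments on $[-N,N]$, then
\begin{equation}\label{E:doob}
\E[\Phi V_+V_-;\ \zeta=x]=\bE\Phi^{(x)}.
\end{equation}
Here and below, $\Phi^{(x)}$ is $\Phi$ evaluated on the configuration translated by $(x,0)$.

\begin{prop}\label{P:stat}
Under $\bP$, the configuration seen from $(z_k,k)$ has law $\bP$ for every $k$, after the constant $t_k:=H_k(z_k)=F_k(z_k)$ is subtracted from $F$ and $H$.
\end{prop}

\begin{proof}
It suffices to treat $k=1$. Work with the Busemann functions of independent weights, and let $\zeta_k$ minimize $H_k-F_k$ on $[-N,N]$. By (P1), the configuration is built from $(F_k,H_k)$ and independent dual weights as above. We claim that, seen from $(\zeta_k,k)$ and normalized there, it converges to $\bP$ in total variation on finite boxes as $N\to\infty$.

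By the arcsine law, $1-|\zeta_k|/N$ is bounded away from zero in probability. Given $\zeta_k=x$, the two walks are conditioned to stay ordered for $N\mp x$ steps on the two sides. On finite windows they converge to the Doob transform above \cite{BD}. By Lemma~\ref{L:tame}, it remains to check that their tameness constant is tight.

By \eqref{E:doob}, on $[-N,N]$ the conditional law has density $1/(V_+V_-\p(\zeta_k=x))$ with respect to the translate of $\bP$. This density is tight under the conditional law. Indeed, $\p(\zeta_k=x)\ge c/N$ by the Sparre Andersen theorem, and $V_\pm/\sqrt N$ are bounded away from zero in probability by convergence to the Brownian meander \cite{Ig}. So the tameness inequalities inside the interval are inherited from $\bP$. For large $K$, the remaining ones fail with unconditioned probability $o(1/N)$. This proves the claim.

By \eqref{E:rec}, $H_0-F_0$ and $H_1-F_1$ are the two partial minima of
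\[
\Psi(x,y)=H_1(y)-F_0(x)-\sum_{i=x}^y\om(i,0),\qquad x\le y.
\]
With probability tending to $1$, the minimizers of $\Psi(\zeta_0,\cdot)$ and $\Psi(\cdot,\zeta_1)$ lie in $[-N,N]$, by Lemma~\ref{L:tame} and the arcsine law. The two minima over $[-N,N]$ are then equal, and by uniqueness both are attained at $(\zeta_0,\zeta_1)$. Hence the paths and normalizations defined from rows $0$ and $1$ agree. Let $N\to\infty$.
\end{proof}

For $k<l$, let $\cM_{k,l}$ be generated by
\[
(F_i,z_i)_{i\le k}\quad\text{and}\quad(H_i,z_i)_{i\ge l},
\]
considered up to a common horizontal translation and a common additive constant. It decreases as the interval $[k,l]$ grows.

We now choose $a$ and $b$. Let $B_w=[-w,w]\times[-R-2,R+1]$. Compute $\phi_0$ with all maxima restricted to the columns in $(-w,w)$, and replace the result by $0$ if it is undefined or exceeds $w$ in absolute value. Call this $\phi^w$. It depends only on the eigenvalues of $M^\pm_x$, $x\le w$, and on the dual weights in $B_w$. By Lemma~\ref{L:tame}, $\phi_0$ has all moments, and $\|\phi_0-\phi^w\|_2$ decays faster than any power of $w$, locally uniformly in $\rho$. The form of the density of $\eta$ gives
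\[
\frac d{d\rho}\bE\phi^w=-\Cov(\phi^w,\tr M_w^++\tr M_w^-).
\]
The differences of these derivatives for consecutive $w$ also decay faster than any power. Thus $\mu(\rho)=\bE\phi_0$ is continuously differentiable, and the derivatives converge to $\mu'(\rho)$ at that rate.

The same applies to $z_1-z_0$. Its mean is $\ka(\rho)$, by the ergodic theorem and Lemma~\ref{L:local}. Since $\ka'(\rho)\ne0$, we may set
\[
b=\mu'(\rho)/\ka'(\rho),\qquad a=\mu(\rho)-b\ka(\rho).
\]
The corresponding approximation $\chi^w$ of $\chi_0$ satisfies $|\chi^w|\le Cw$ and, for every $q$,
\begin{equation}\label{E:centred}
\|\chi_0-\chi^w\|_2+|\bE\chi^w|+\big|\bE[\chi^w(\tr M_w^++\tr M^-_w)]\big|=O(w^{-q}).
\end{equation}

\section{The bridge representation}\label{S:bridge}

Let $T_w\in\R^7$ consist of the traceless part of $M_w^+$, the traceless part of $M_w^-$, and $\tr M_w^++\tr M_w^-$. This is a random walk in $w$. Define the decreasing family
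\[
\cG_w=\sigma\big(T_w,\ (\eta_i)_{|i|>w},\ \text{dual weights outside }B_w\big).
\]
To \textbf{resample the bridge of width $w$} means to draw a conditionally independent copy of all the variables given $\cG_w$.

Resampling adds $\delta I$ to $M_w^+$ and subtracts $\delta I$ from $M_w^-$, for some $\delta\in\R$. By \eqref{E:wishart}, it therefore adds the same constant $\delta$ to $F_0(x)$ and $H_0(x)$ for all $|x|\ge w$.

In this section and the next, $\ep>0$ is small and fixed, and $j\to\infty$. A quantity is \textbf{negligible} if it decays faster than any power of $j$. The constant in a factor $j^{C\ep}$ does not depend on $\ep$. Put $w_0=\lceil j^\ep\rceil$ and $\tilde\chi=\chi^{w_0}$.

\begin{prop}\label{P:bridge}
Uniformly in $w_0^4\le w\le j$, we have $|\bE[\tilde\chi\mid\cG_w]|\le w_0^4/w$ outside an event of negligible probability.
\end{prop}

\begin{proof}
The variable $\tilde\chi$ is unchanged if one unitary matrix is applied to all $\eta_i$ with $i>0$, or to all those with $i<0$. So it is orthogonal to the traceless coordinates of $T_{w_0}$. With \eqref{E:centred}, this shows that $\bE\tilde\chi$ and $\bE[\tilde\chi T_{w_0}]$ are negligible.

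The conditional expectation is a function of $T_w$. Let $A\subset\R^7$ be the set where it exceeds $w_0^4/w$, and put
\[
p=\bP(T_w\in A),\qquad U(s)=\bP(T_w-T_{w_0}+s\in A).
\]
We claim that for every fixed $q\ge2$,
\begin{equation}\label{E:score}
|\nabla U|\le Cw^{-1/2}U^{1-1/q},\qquad|\nabla^2U|\le Cw^{-1}U^{1-1/q}.
\end{equation}
The matrix $M^\pm_m$ has density proportional to $(\det M)^{m-2}e^{-\rho\tr M}$ on positive matrices. For a large fixed $m=m(q)$ this density is $C^1$, and its logarithmic gradient is centred and lies in $L^q$. Split $(w_0,w]$ into blocks of length $m$ and a remainder. Since $T$ is a surjective linear function of $(M^+,M^-)$, a derivative in $s$ can be integrated by parts against the density of any one block.

Averaging over the blocks writes $\nabla U$ as the expectation of the indicator in $U$ times an average of order $w$ independent centred variables. That average has $L^q$ norm $O(w^{-1/2})$. For $\nabla^2U$, use one half of the blocks for each derivative, which gives a product of two independent averages. H\"older's inequality proves \eqref{E:score}.

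Outside a negligible event, $T_{w_0}$ lies in a ball of radius $Cw_0$ about $0$. Since $p=\bE U(T_{w_0})$, we have $U\le2p$ somewhere in this ball. By \eqref{E:score}, $U^{1/q}$ is $Cw^{-1/2}$-Lipschitz. As $w\ge w_0^4$, it follows that $U\le C(p+w_0^{-q})$ on the whole ball. Expand $U$ to first order at $0$. The constant and linear terms contribute negligibly, so
\[
p\,\frac{w_0^4}w\le\bE[\tilde\chi\,U(T_{w_0})]\le C\,\frac{w_0^3}w\,(p+w_0^{-q})^{1-1/q}+\text{negligible}.
\]
This forces $p\le Cw_0^{-q}$. Since $q$ is arbitrary, $p$ is negligible. The same argument applies to $-\tilde\chi$.
\end{proof}

\section{Three jammed lines}\label{S:jam}

We now show that a resampled bridge is soon forgotten. Ordered walks are said to \textbf{interlace} if, at each step, the new position of each walk lies below the old position of the walk above it.

\begin{lemma}\label{L:three}
Start the eigenvalue chain from two distinct points, and start an independent $\rho$-walk above or below both. Suppose the three starting points lie in an interval of length $A$. For $m\ge3$, the probability that the three interlace for $m$ steps, and that the final eigenvalue gap is at most $A'$, is at most $CA^2A'm^{-3/2}$.
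\end{lemma}

\begin{proof}
Let $p_m$ be the density of a sum of $m$ exponentials of rate $\rho$. Three independent walks, killed when they fail to interlace, have one-step kernel $\det[p_1(y_k-x_i)]$. By the Cauchy--Binet formula, their $m$-step kernel is $\det[p_m(y_k-x_i)]$.

Replace the rows by divided differences in $x$ of orders $0,1,2$. This extracts the factor $\prod_{i<k}|x_i-x_k|$. Up to constants, the new rows are averages of translates of $p_m,p_m',p_m''$. Their $L^1$ norms are $1$, $O(m^{-1/2})$ and $O(m^{-1})$. The survival probability is therefore at most $Cm^{-3/2}\prod_{i<k}|x_i-x_k|$. Passing to the eigenvalue chain multiplies the measure by the final gap and divides it by the initial gap.
\end{proof}

\begin{prop}\label{P:forget}
Let $w_0\le w\le j^{2/3-10\ep}$. The probability that resampling the bridge of width $w$ changes the data generating $\cM_{-j,j}$ is at most $Cj^{C\ep}w^2j^{-4/3}$.
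\end{prop}

\begin{proof}
Suppose that in neither configuration does a dual geodesic from row $j$ meet $B_w$. By \eqref{E:forward}, $H_j$ then changes by the constant $\delta$, and its roots do not change. By \eqref{E:interface}, neither does $z_j$. The same follows for all higher rows. The rotated statement covers the lower rows, with the same $\delta$. So it suffices to bound the probability that some dual geodesic from row $j$ meets $B_w$. We discard negligible events throughout.

\textbf{Step 1: Producing a third line.}\quad Let the dual geodesic of $(y,j)$ meet $B_w$, and put $u=2w$. By Lemma~\ref{L:tame} with $K=\log^2j$, its root $x_0$ lies in $[-u,u]$. By Lemma~\ref{L:local} with $K=j^\ep$ and the monotonicity of roots, $|y-\ka j|\le j^{2/3+\ep}$.

Let $J^\pm$ be the Busemann functions of the dual weights along row $1$, with parameters $\rho_\pm=\rho\pm j^{-1/3+2\ep}$. By (P3), the comparison in (P2) applies on $[-j^{2/3},j^{2/3}]$ for all such $y$ at once. Optimality of $x_0$ gives, on that interval,
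\[
H_0(x)-H_0(x_0)\le\begin{cases}J^-(x)-J^-(x_0),&x\ge x_0,\\ J^+(x)-J^+(x_0),&x\le x_0.\end{cases}
\]
Put $A=j^\ep\sqrt w$ and $m=\lfloor j^{2/3-4\ep}\rfloor$. On $[-u,u]$, all increments of $H_0$ and $J^\pm$ are within $A/2$ of those of $x/\rho$. Hence both of the following events occur:
\begin{align*}
E_+&=\{H_0(x)-H_0(u)\le J^-(x)-J^-(u)+A\text{ for }u\le x\le u+m+2\},\\
E_-&=\{H_0(-x)-H_0(-u)\le J^+(-x)-J^+(-u)+A\text{ for }u\le x\le u+m+2\}.
\end{align*}
They are independent, by (P2) and the independence of $M^+$, $M^-$ and $\xi$.

\textbf{Step 2: Bounding each side.}\quad Since $m(\rho_\pm-\rho)^2\le1$, the likelihood ratio between $m+2$ steps of a $\rho_\pm$-walk and of a $\rho$-walk has bounded moments of every order. At the cost of a factor $j^\ep$ we may therefore treat $J^\pm$ as $\rho$-walks.

On $E_+$, the walk $x\mapsto H_0(u)+A+J^-(x+1)-J^-(u)$ interlaces the eigenvalues of $M_x^+$ from above for $m$ steps, starting at $x=u$. On $E_-$, the walk
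\[
x\mapsto-H_0(-u)-A+J^+(-u)-J^+(2-x)
\]
interlaces the eigenvalues of $M^-_x$ from below for $m$ steps, starting at $x=u+2$. In both cases the starting points lie within $3A$ of each other, and the final gap is at most $j^\ep\sqrt m$. Lemma~\ref{L:three} gives $\bP(E_\pm)\le Cj^{4\ep}w/m$. Multiply the two bounds.
\end{proof}

\section{The stationary central limit theorem}\label{S:sclt}

\begin{proof}[Proof of Theorem~\ref{T:decor}]
Let $Z$ be $\cM_{-j,j}$-measurable with $\|Z\|_2=1$. Let $Z'$ be its value after resampling the bridge of width $w$, and let $N_w$ be the event in Proposition~\ref{P:forget}. If $\bE[\psi\mid\cG_w]=0$, then $\bE[\psi Z']=0$, and so
\begin{equation}\label{E:swap}
|\bE[\psi Z]|=|\bE[\psi(Z-Z')]|\le2\|\psi\mathbf 1_{N_w}\|_2.
\end{equation}
Let $w_i=2^{i-1}w_0^4$ for $1\le i\le I$, where $I$ is the last index with $w_I\le j^{2/3-10\ep}$. Write
\[
\tilde\chi=\sum_{i=1}^I\psi_i+\bE[\tilde\chi\mid\cG_{w_I}],
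\]
where $\psi_1=\tilde\chi-\bE[\tilde\chi\mid\cG_{w_1}]$ and $\psi_i=\bE[\tilde\chi\mid\cG_{w_{i-1}}]-\bE[\tilde\chi\mid\cG_{w_i}]$ for $i\ge2$.

Always $|\psi_i|\le Cw_0$, and by Proposition~\ref{P:bridge}, $|\psi_i|\le Cw_0^5/w_i$ outside a negligible event. Proposition~\ref{P:forget} and \eqref{E:swap} give $|\bE[\psi_iZ]|\le Cj^{-2/3+C\ep}$. The last term has $L^2$ norm at most $Cj^{-2/3+C\ep}$, again by Proposition~\ref{P:bridge}. Finally, $I=O(\log j)$, the norm $\|\chi_0-\tilde\chi\|_2$ is negligible, and $\ep$ is arbitrary.
\end{proof}

\begin{prop}\label{P:sclt}
Under $\bP$, the limit $\sigma^2=\lim\bE X_n(1)^2$ exists, $X_n\Rightarrow\sigma B$, and $\|X_n\|_\infty^2$ is uniformly integrable. Moreover, for every real $\alpha$,
\begin{equation}\label{E:cond}
\bE[e^{i\alpha X_n(1)}\mid\cM_{0,n}]\to e^{-\alpha^2\sigma^2/2}\qquad\text{in }L^1.
\end{equation}
\end{prop}

We use the following theorem of Maxwell and Woodroofe \cite{MW} and Peligrad and Utev \cite{PU}. Let $S_n$ be the partial sums of a centred $L^2$ function of a stationary ergodic Markov chain $(Y_k)$, and suppose $\sum_nn^{-3/2}\|\E[S_n\mid Y_0]\|_2<\infty$. Then $S_n$ differs by $o(\sqrt n)$ in $L^2$ from a martingale with stationary ergodic increments. It satisfies the functional central limit theorem, and $\max_{k\le n}S_k^2/n$ is uniformly integrable.

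\begin{proof}
\textbf{Step 1: Ergodicity.}\quad Let $\psi$ be a bounded function of finitely many $\eta_i$ and dual weights, and take $R$ large enough to cover their rows. By reverse martingale convergence and the Hewitt--Savage law, $\bE[\psi\mid\cG_w]\to\bE\psi$ in $L^2$. Apply \eqref{E:swap} to $\psi-\bE[\psi\mid\cG_{w_0}]$ to see that $\bE[\psi\mid\cM_{-j,j}]\to\bE\psi$. Thus $\bigcap_j\cM_{-j,j}$ is trivial.

Let $Y_k$ be $(H_i,z_i)_{i\ge k}$ seen from $(z_k,k)$, with $t_k$ subtracted. Since $Y_{k+1}$ is a function of $Y_k$, the sequence $(Y_{-k})$ is a stationary Markov chain. It is ergodic by the triviality just proved. The variable $\chi_{k+R}$ is a function of $Y_k$. By Theorem~\ref{T:decor}, the conditional expectations in the criterion above are $O(n^{1/3+\ep})$. Reversing the order of summation gives all claims except \eqref{E:cond}.

\textbf{Step 2: Conditioning on both ends.}\quad Let $r=\lfloor n^{9/10}\rfloor$. For $1\le k\le n/r-1$ set
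\[
A_k=\sum_{j=kr}^{(k+1)r-1}\chi_{j+R},\qquad A_k'=A_k-\bE[A_k\mid\cM_{0,(k+1)r}].
\]
Since $A_k$ is $\cM_{0,kr}$-measurable, the $A'_k$ are martingale differences when $k$ is run downward. Their initial $\sigma$-algebra contains $\cM_{0,n}$. By Theorem~\ref{T:decor} and stationarity,
\[
\sum_k\|A_k-A'_k\|_2\le C(n/r)r^{1/3+\ep}=o(\sqrt n).
\]
Also $\|\sqrt nX_n(1)-\sum_kA_k\|_2=O(\sqrt r)$ by Step 1.

The variables $A_k^2/r$ are uniformly integrable, so $\bE\max_k(A'_k)^2=o(n)$. The martingale approximation and the ergodic theorem give $\bE[A_k^2/r\mid Y_{(k+1)r}]\to\sigma^2$ in $L^1$. By the weak law for uniformly integrable martingale differences, $n^{-1}\sum_kA_k^2\to\sigma^2$ in probability. The same then holds for the $A_k'$.

These are the hypotheses of the martingale central limit theorem \cite{McL}. They remain true after conditioning on any events in $\cM_{0,n}$ with probability bounded away from zero. This implies \eqref{E:cond}.
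\end{proof}

We need a version for several intervals. Fix $0<s_0<\dots<s_p\le1$, put $n_l=\lfloor s_ln\rfloor$, and set
\[
\Xi_n=\exp\Big(i\sum_{l=1}^p\alpha_l\big(X_n(s_l)-X_n(s_{l-1})\big)\Big)-\exp\Big(-\frac{\sigma^2}2\sum_{l=1}^p\alpha_l^2(s_l-s_{l-1})\Big).
\]
If $Z_n$ is bounded in $L^2(\bP)$ and is a function of $F_0$, $H_n$ and $(z_{n_l},t_{n_l})_{l\le p}$, then
\begin{equation}\label{E:joint}
\bE[Z_n\Xi_n]\to0.
\end{equation}
To see this, drop $R+1$ terms at both ends of each increment. Then $Z_n$ and all increments except the $l$th are $\cM_{n_{l-1},n_l}$-measurable. Apply \eqref{E:cond} to one increment at a time.

\section{Semi-infinite and finite geodesics}\label{S:transfer}

In this section $\p$ is the law of independent weights. Until the last proof, the path is the semi-infinite geodesic from the origin, and $t_k=H_k(z_k)$. We approximate $\p$ by a reweighting of $\bP$ whose density depends only on $F_0$. By \eqref{E:joint}, such a density does not affect the Gaussian limit.

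Fix $\ep>0$, let $C\le K\le n^{1/20}$, and put $w=\lfloor n^{2/3}/K\rfloor$ and $W=\lfloor Kn^{2/3}\rfloor$. Call $\Phi$ \textbf{admissible} if it depends only on $(z_j)_{\ep n\le j\le n}$ and on differences of $H$ between the following vertices: those in rows $\ep n\le j\le n$ within distance $R+1$ of this part of the path, and those in row $n$ within $W/2$ of $\ka n$.

\begin{lemma}\label{L:tilt}
There are nonnegative functions $D_x$ of $F_0$, $|x|\le w$, with $\|\sum_xD_x\|_{L^2(\bP)}\le\exp(\log^8K)$, such that every admissible $\Phi$ with values in $[0,1]$ satisfies
\[
|\E\Phi-I(\Phi)|\le\frac{I(\Phi)}{\log K}+K^{-c},\qquad\text{where }I(\Phi)=\sum_x\bE[D_x\Phi^{(x)}].
\]
\end{lemma}

\begin{proof}
Let $A=\log^3K$. Under a new law $\mathbb Q$, keep $H$ in the rows $\ge0$ as it is, and let $F_0$ be an independent walk with exponential increments. For $w/2<i\le W$, its $i$th increment to the right of $0$ has mean $(1-A/\sqrt i)/\rho$, and its $i$th increment to the left has mean $(1+A/\sqrt i)/\rho$. The other means are $1/\rho$. The density $D$ of this walk with respect to a $\rho$-walk satisfies
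\[
\E D^4\le\exp\Big(C\sum_{w/2<i\le W}A^2/i\Big)\le\exp(C\log^7K).
\]
Normalize $F_0(0)=H_0(0)=0$. Under $\mathbb Q$, the mean of $(H_0-F_0)(x)$ is a number $d(|x|)$, which is comparable to $A\sqrt{|x|}$ for $w\le|x|\le W$. With probability at least $1-1/K$, the deviation from this mean is at most $\log K\sqrt{w+|x|}$ on all of $[-W,W]$. Define $\zeta$ and $V_\pm$ as in \eqref{E:doob} with $N=W$, and put $V=\rho^2d(W)^2$. On this event,
\[
|\zeta|\le w,\qquad V_+V_-/V=1+O(\log^{-2}K).
\]
Also $V_+V_-/V$ is bounded in $L^2(\mathbb Q)$.

Set $D_x=D^{(x)}/V$. By Cauchy--Schwarz and \eqref{E:doob},
\begin{equation}\label{E:Dnorm}
\Big\|\sum_xD_x\Big\|_2^2\le(2w+1)\sum_x\bE D_x^2\le\frac{2w+1}{V^2}\,\E[D^2V_+V_-]\le\exp(C\log^7K).
\end{equation}

Let $\Phi_\circ$ be $\Phi$ computed for the path from $(\zeta,0)$, with the maximum in \eqref{E:forward} restricted to $[-W,W]$. Set it to $0$ if $|\zeta|>w$ or if $|z_j-\ka j|>W/4$ for some $j\le n$. By (P4) and Lemma~\ref{L:local}, $\mathbb Q(\Phi_\circ\ne\Phi)\le CK^{-c}$. Applying \eqref{E:doob} conditionally on the dual weights gives
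\[
\E_{\mathbb Q}[\Phi_\circ V_+V_-/V]=\sum_x\bE[D_x\Phi_\circ^{(x)}].
\]
The left side is $(1+O(\log^{-2}K))\E\Phi+O(K^{-c})$. On the right, Lemma~\ref{L:local} gives $\bP(\Phi_\circ^{(x)}\ne\Phi^{(x)})\le Ce^{-cK}$. By \eqref{E:Dnorm} and Cauchy--Schwarz, the right side is within $\exp(C\log^7K-cK)$ of $I(\Phi)$.
\end{proof}

\begin{prop}\label{P:semi}
Under $\p$ we have $X_n\Rightarrow\sigma B$. Moreover, let $Z_n$ be uniformly bounded functions of $(z_{n_l},t_{n_l}-t_{n_0})_{l\le p}$ and of the increments of $H_n$ within $n^{2/3}$ of $x_n$. Then for every bounded continuous $\Psi$ on $C[0,1]$,
\[
\E\big[Z_n\big(\Psi(X_n)-\E\Psi(\sigma B)\big)\big]\to0.
\]
\end{prop}

\begin{proof}
We first control the start of the path. For $C\le t\le m$, apply Lemma~\ref{L:tilt} with $n=3m$, $\ep=1/4$ and $\log K=(\log t)^{1/9}$. Cauchy--Schwarz and the $L^2$ bound in Proposition~\ref{P:sclt} give
\[
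\p\Big(\max_{m\le k\le2m}\Big|\sum_{m\le j<k}\chi_j\Big|>t\sqrt m\Big)\le\frac{Ce^{\log^8K}}t+K^{-c}\le Ce^{-c(\log t)^{1/9}}.
\]
Use this for dyadic $m\in[n^{1/4},\delta n]$, with $t=(n/m)^{1/4}$. The thresholds sum to at most $C\delta^{1/4}\sqrt n$, and the sum of the probabilities tends to $0$ with $\delta$. With high probability, the first $2n^{1/4}$ rows contain $O(n^{1/4})$ vertices of the path, and all nearby weights are $O(\log n)$. Thus $\sup_{s\le\delta}|X_n(s)|\to0$ in probability as $n\to\infty$ and then $\delta\to0$.

Tightness on $[\delta,1]$ follows from tightness under $\bP$, by Lemma~\ref{L:tilt} with $2n$ rows and a large fixed $K$. So $X_n$ is tight.

It remains to show that $\E[Z_n\Xi_n]\to0$, for every refinement of the times $s_l$. Take $\ep<s_0$. After dropping boundedly many terms from $\Xi_n$, we may apply Lemma~\ref{L:tilt} to the positive and negative parts of the real and imaginary parts of $Z_n\Xi_n$. Since $\Xi_n$ is unchanged by translation,
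\[
\E[Z_n\Xi_n]=\bE\Big[\Xi_n\sum_xD_xZ_n^{(x)}\Big]+O(1/\log K).
\]
For fixed $K$, the first term on the right tends to $0$ by \eqref{E:joint}. Now let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fclt}]
We steer the semi-infinite geodesic to the endpoint of $\Ga_n$. Fix $\ep>0$, a small $\delta$ and a large $A$. Let $u=\lfloor\delta n^{2/3}\rfloor$ and
\[
E_n=\{H_n(x_n\pm u)-H_n(x_n)\ge\pm u/\rho+An^{1/3}\text{ for both signs}\}.
\]
The probability of $E_n$ is bounded away from zero, and $E_n$ is independent of the weights below row $n$. By \eqref{E:rec}, the semi-infinite geodesic enters row $n$ at the maximizer of
\begin{equation}\label{E:exit}
y\mapsto G(0,(y,n-1))-H_n(y).
\end{equation}

Couple the conditioned walk $H_n$ with an unconditioned walk that has the same value at $x_n$ and the same increments outside $[x_n-u,x_n+u]$. For the unconditioned walk, (P5) says that the maximum of \eqref{E:exit} exceeds its value at $x_n$ by a tight multiple of $n^{1/3}$. Outside the interval, the conditioned walk is higher by at least $An^{1/3}$ minus a tight multiple of $n^{1/3}$. So for large $A$, given $E_n$, the maximizer lies in the interval with probability close to $1$. By (P4), for small $\delta$ the semi-infinite geodesic then agrees with $\Ga_n$ below row $(1-\ep)n$ with probability close to $1$.

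Apply Proposition~\ref{P:semi} with the extra factor $\mathbf 1_{E_n}$ in $Z_n$. It follows that for $\Ga_n$, the process $X_n$ converges to $\sigma B$ on $[0,1-2\ep]$. It is also asymptotically independent of the positions $z_{n_l}$ and of the passage times between them, for any times $s_l<1-2\ep$.

The same result applies to the rotated geodesic and the rotated observable. Since $\bP$ is stationary and rotation invariant, that observable has the same function $\mu(\rho)$, and hence the same $a$ and $b$. Therefore the oscillation of $X_n$ on $[1-2\ep,1]$ is small in probability, and $X_n\Rightarrow\sigma B$ on $[0,1]$.

In any joint subsequential limit, $\sigma B$ is independent of $\Pi$ together with the lengths of the interior segments of $\Pi$. These lengths determine $L$, by continuity of the directed landscape.
\end{proof}

\section{Positivity of the variance}\label{S:var}

\begin{proof}[Proof of Theorem~\ref{T:clt}]
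The convergence is that of $X_n(1)$, with $\mu=a+b\ka$. If $g$ is affine, then the sum is an affine function of the passage time, so $\sigma=0$. We prove the two positivity claims under $\bP$.

\textbf{Step 1: A local criterion.}\quad Fix an integer $m>10(R+1)$. Let $\Lambda$ be a finite subset of a translate of $(m\Z)^2$, lying between rows $m$ and $n-m$. On any rectangle, the map from $H$ to $\xi$ is triangular with unit Jacobian. Hence, given $H$ off $\Lambda$, the values $H(v)$, $v\in\Lambda$, are independent. Each has density proportional to $e^{-\xi(v)-\xi(v+e_1)-\xi(v+e_2)}$ on the interval that keeps $H$ increasing in both coordinates.

For each $v\in\Lambda$, condition further on the positions after two steps of the paths started from $v-e_1$ and from $v-e_2$. This preserves independence. It also fixes our path, except for at most one vertex near each $v$. Thus $\sqrt nX_n(1)$ becomes a constant plus a sum of independent terms, one for each $v$. Let $s(v)\ge0$ be the conditional variance of the term at $v$. It is given by a fixed function of the configuration near $v$.

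Let $\Lambda$ exhaust the translate within these rows, and average over the $m^2$ translates. By stationarity,
\[
\sigma^2\ge m^{-2}\,\bE\sum_{x\in\Z}s(x,1).
\]
So it suffices to show that $s(2,1)>0$ with positive probability.

\textbf{Step 2: Two patterns.}\quad With positive probability $H(0,1)<H(1,0)$, so that the path steps from $(0,0)$ to $(0,1)$. Condition on this, on row $0$, on the columns to the left of $0$, and on $H(0,1)$. The other values of $H$ on $\{0,\dots,4\}\times\{1,\dots,4\}$ then have positive density at every array that is increasing in both coordinates and has a large enough minimum. We take this minimum larger than $H(4,0)$. Then the first two steps from $(2,0)$ do not depend on $H(2,1)$.

For $f=g(\om)$, require $H(0,2)>H(3,1)$. The path runs through $(1,1),(2,1),(3,1)$ for every value of $H(2,1)$ between $H(1,1)$ and $H(3,1)$. The only weights on the path that vary are $\om(1,1)$ and $\om(2,1)$. They range over all positive pairs with sum $H(3,1)-H(1,1)$, and this sum has positive density on $(0,\infty)$. If $\sigma=0$, then $g(x)+g(y)$ agrees almost everywhere with a function of $x+y$. Applying $\partial_x-\partial_y$ in the sense of distributions shows that $g'$ is constant.

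For corners, require
\[
H(1,1)<H(0,2),\qquad H(2,2)<\min(H(3,1),H(1,3)),\qquad H(2,3)<H(3,2).
\]
The path passes through $(0,1),(1,1),(2,2),(2,3)$. It goes from $(1,1)$ to $(2,2)$ through $(2,1)$ if $H(2,1)<H(1,2)$, and through $(1,2)$ otherwise. Both cases have positive conditional probability. The first produces one corner and the second three, so $s(2,1)>0$.
\end{proof}

\end{document}
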